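\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}
\title{Exceptional Collections and Infinite Torsion in Chow Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
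\begin{abstract}
We construct a smooth complex projective variety which admits a full exceptional collection and has a Griffiths group with infinite $2$-torsion. In particular, its Grothendieck group is free of finite rank, while its Chow ring is not finitely generated. The variety can be chosen to be rational.
\end{abstract}
\maketitle

\section{Introduction}
A full exceptional collection on a smooth complex projective variety $X$ is a semiorthogonal decomposition of $D^b(X)$ into copies of the derived category of a point. If there is one, then $K_0(X)$ is free of finite rank, and so the Chow groups of $X$ are finitely generated up to torsion.

Much more is known if denominators are allowed. Marcolli--Tabuada \cite{MT} and Galkin--Katzarkov--Mellit--Shinder \cite{GKMS} showed that the rational Chow motive of such a variety is a sum of Lefschetz motives. By Bernardara--Tabuada \cite{BT} it suffices to invert $(2\dim X)!$, and Gorchinskiy \cite{Gor} proved the integral statement in dimension at most three. Over non-closed fields, quadrics show that $K$-theory does not control the integral motive \cite{BT,Gor}, and their Chow groups may have infinite torsion by Karpenko--Merkurjev \cite{KM}. These examples become cellular over an algebraic closure.

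Over $\C$, Schoen \cite{Schoen02} found the first varieties with infinite Chow groups modulo a prime. Totaro \cite{Tot} obtained examples for all primes, and Diaz \cite{Diaz} treated products of elliptic curves. Schreieder \cite{Sch} then showed that the Griffiths group $\Griff^j(X)$, of homologically trivial codimension $j$ cycles modulo algebraic equivalence, can have infinite $2$-torsion. None of these varieties has a full exceptional collection. This leaves the problem whether a complex variety with a full exceptional collection must at least have finitely generated Chow groups. We show that the answer is negative.

\begin{theorem}\label{thm:main}
There is a smooth complex projective variety $X$ of dimension $30$ with a full exceptional collection, such that $\CH^{11}(X)/2$ is infinite and $\Griff^{11}(X)$ contains infinitely many elements of order $2$.
\end{theorem}

Thus finite generation of $K_0$ does not imply finite generation of the Chow groups, even for smooth projective varieties over an algebraically closed field. We only treat the prime $2$, and we have not tried to minimise the dimension.

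Blowing up $X$ inside a projective space shows that a rationality assumption does not help.

\begin{corollary}\label{cor:main}
For every $m\geq 61$ there is a smooth complex projective rational $m$-fold $X'$ with a full exceptional collection, such that $\Griff^j(X')$ has infinite $2$-torsion for all $12\leq j\leq m-20$.
\end{corollary}

The variety in Theorem \ref{thm:main} is a product $X_1\times X_2\times X_3$. Here $X_i$ resolves the quotient of $Q\times E_i$ by an involution $(\sigma,-1)$, where $Q$ is a quadric bundle over a fourfold and $E_i$ is a very general elliptic curve. As in \cite{Sch}, the cycles are detected through exterior products with a torsion cycle. In \cite{Sch} that cycle lives on a very general Enriques surface, which is then degenerated. Our variety $Q$ is defined over $\overline\Q$, so we need a statement which imposes no genericity on the first factor.

\begin{theorem}\label{thm:product}
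Let $V$ be a smooth projective variety over $\overline\Q$ and let $T\in\CH^k(V)$ have nonzero class in $H^{2k}(V,\Z/2)$. Let $\lambda_1,\lambda_2,\lambda_3\in\C$ be algebraically independent over $\Q$, let $E_i$ be the elliptic curve $y^2=x(x-1)(x-\lambda_i)$, and put $Z:=E_1\times E_2\times E_3$. Then the map
$$\CH^2(Z)/2\longrightarrow\CH^{k+2}(V_\C\times Z)/2,\qquad z\longmapsto T\times z$$
has infinite image.
\end{theorem}

\subsection{Special involutions}
The derived category of an elliptic curve $E$ has no exceptional objects, but the stack $[E/\pm1]$ has a full exceptional collection. If $\sigma$ fixes the members of a full exceptional collection on $Q$, then $E$ enters the derived category of $[(Q\times E)/(\sigma,-1)]$ only through this stack. The anti-invariant cycles on $E$ can still contribute to the Chow groups, provided that $\sigma$ moves some cycle class on $Q$. The next result says that the two requirements are compatible.

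\begin{theorem}\label{thm:involution}
There are a smooth complex projective ninefold $Q$, an involution $\sigma$ of $Q$ and a cycle $l\in\CH^3(Q)$, all defined over $\overline\Q$, such that:
\begin{enumerate}
\item\label{it:coll} $Q$ has a full exceptional collection whose members are $\sigma$-invariant up to isomorphism;
\item\label{it:fix} every component of the fixed locus of $\sigma$ has a full exceptional collection;
\item\label{it:move} the class of $l-\sigma_*l$ in $H^6(Q,\Z/2)$ is nonzero.
\end{enumerate}
\end{theorem}

\subsection{Outline of the proofs}
In \S\ref{sec:quotient} we resolve a quotient $(\PP^1)^4/(\Z/2)^4$. The resulting fourfold $W$ has a full exceptional collection, by a mutation argument of Krug--Ploog--Sosna \cite{KPS}. It also carries a nontrivial Brauer class of the kind found by Saltman \cite{Sal} and Bogomolov \cite{Bog}, which we represent by a smooth conic bundle. The vanishing of odd topological $K$-theory forces the associated orthogonal bundle $\mathcal V$ of rank three to have $c_3(\mathcal V)\neq0$ modulo $2$. In \S\ref{sec:quadric} we take for $Q$ the quadric bundle of $\mathcal V\oplus\mathcal V\oplus\OO$. The involution exchanges two isotropic subbundles, and $c_3(\mathcal V)$ distinguishes their classes.

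Theorem \ref{thm:product} is proved in \S\ref{sec:degeneration} by means of two degenerations. The first, to nodal curves, gives a linear form $\rho$ on the third unramified cohomology of $Z$ which controls products with $T$. Residue arguments of this type go back to Gabber \cite{Gab} and Schoen \cite{Schoen00}. The second, to a threefold isogenous to a hyperelliptic Jacobian, shows that the Galois conjugates of $\rho$ span an infinite-dimensional space. Here we use the Galois action as Bloch--Esnault \cite{BE} and Totaro \cite{Tot} do, together with Nori's idea \cite{Nori} of moving the hyperelliptic locus by isogenies. The local invariant that appears is a version of the harmonic volume of a hyperelliptic curve \cite{Har}, and we compute it by counting Weierstrass points.

\section{Preliminaries}

\subsection{Notations}
All fields have characteristic zero, and $G_F$ is the absolute Galois group of a field $F$. Cohomology is \'etale cohomology with coefficients in $\Z/2$, unless other coefficients are shown. The Kummer class of a function $f$ is denoted by $(f)$, and $\int$ is the push-forward along a smooth proper morphism. Projective bundles parametrize lines.

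\subsection{Residues and coniveau}
Let $V$ be a smooth variety and let $S\subset V$ be closed of codimension at least $j$. By purity, $H^i(V)\to H^i(V\setminus S)$ is injective for $i<2j$, and there is an exact sequence
\begin{equation}\label{eq:gysin}
0\to H^{2j-1}(V)\to H^{2j-1}(V\setminus S)\overset{\partial}{\to} Z^j_S(V)/2\overset{\cl}{\to}H^{2j}(V),
\end{equation}
where $Z^j_S(V)$ is the group of codimension $j$ cycles supported on $S$. We write $N^jH^i(V)$ for the classes that vanish outside some closed subset of codimension at least $j$. In particular $N^{k+1}H^{2k}(V)=0$.

Let $V$ be smooth and proper over $F$, and let $a\in H^i(F(V))$ have no residue along the divisors of $V$. Then $a$ has a value in $H^i(\kappa(v))$ at every point $v\in V$. For any extension $L/F$, evaluation induces a homomorphism
\begin{equation}\label{eq:pairing}
\CH_0(V_L)\longrightarrow H^i(L),
\end{equation}
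see \cite[\S2.4]{Mer}.

\subsection{Abel--Jacobi classes}
Let $F$ be a field with $G_F\simeq\widehat\Z$, topologically generated by $\gamma$. Let $V$ be a smooth projective threefold over $F$, and let $z$ be a one-cycle on $V$ with support $S$ whose class in $H^4(V_{\overline F})$ vanishes. By \eqref{eq:gysin} there is $\xi\in H^3((V\setminus S)_{\overline F})$ with $\partial\xi=z$, and $\gamma\xi-\xi$ lies in $H^3(V_{\overline F})$. The cocycle $\gamma\mapsto\gamma\xi-\xi$ represents the element of $H^1(F,H^3(V_{\overline F}))$ that $\cl(z)$ defines through the Hochschild--Serre spectral sequence, see \cite[Lemma 9.4]{Jan}. This spectral sequence is multiplicative. Hence, for $u\in H^3(V)$,
\begin{equation}\label{eq:AJ}
\int_{V_{\overline F}}(\gamma\xi-\xi)\cup u=\int_{V/F}\cl(z)\cup u\quad\text{in }\Z/2=H^1(F).
\end{equation}

\subsection{Twisted derived categories}\label{sb:twisted}
We use the standard semiorthogonal decompositions for projective bundles, blow-ups and root stacks. They hold for algebraic stacks, see \cite{Orl,BS}. Applied to a $\mathbb G_m$-gerbe and restricted to objects of weight one, they give the same decompositions for twisted derived categories.

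Let a finite group $A$ act on smooth complex projective varieties $Y_1$ and $Y_2$, and let $\beta\in H^2(A,\C^*)$. Suppose that $Y_1$ has a full exceptional collection $(G_a)$ of objects which are $A$-invariant up to isomorphism. Then $A$ preserves the decomposition of $D^b(Y_1\times Y_2)$ into the categories $G_a\boxtimes D^b(Y_2)$. By Elagin's descent theorem \cite{Ela09,Ela12}, applied to a central extension of $A$, there is a semiorthogonal decomposition
\begin{equation}\label{eq:elagin}
D^b([(Y_1\times Y_2)/A],\beta)=\big\langle D^b([Y_2/A],\beta-\beta_a)\big\rangle_a,
\end{equation}
where $\beta_a\in H^2(A,\C^*)$ is the obstruction to linearizing $G_a$. If $Y_2$ is a point, the components are derived categories of projective representations, so they have full exceptional collections.

\subsection{A result of Krug--Ploog--Sosna}
For $A=\Z/2$ and trivial twists, the following is contained in \cite{KPS}. We adapt their argument.

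\begin{proposition}\label{prop:KPS}
Let a finite group $A$ act on a smooth complex projective variety $Y$ with stabilizers of order at most two. Suppose that each component $F$ of the non-free locus has codimension at least two and has a full exceptional collection, and that every element of $A$ preserving $F$ fixes $F$ pointwise. Let $\widetilde Y$ be the blow-up of the non-free locus. Then $X:=\widetilde Y/A$ is smooth and projective.

Let $\alpha\in\Br(X)$ and $\beta\in H^2(A,\C^*)$ have the same pull-back to $[\widetilde Y/A]$. If $D^b([Y/A],\beta)$ has a full exceptional collection, then so does $D^b(X,\alpha)$.
\end{proposition}

\begin{proof}
The components $F$ are smooth and disjoint. The involution $g$ that fixes $F$ acts by $-1$ on its normal bundle. Hence $g$ acts on $\widetilde Y$ as a reflection along the exceptional divisor $p\colon D\to F$. So $X$ is smooth, and $[\widetilde Y/A]$ is the square root stack of $X$ along the branch divisor.

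Choose one $F$ in each $A$-orbit and let $c$ be its codimension. The corresponding divisor of $[\widetilde Y/A]$ is $j\colon D\times B\langle g\rangle\to[\widetilde Y/A]$. Fix a trivialization of $\beta$ on $\langle g\rangle$. The twisted derived category of this divisor is then a direct sum $D^b(D)_+\oplus D^b(D)_-$, according to the sign by which $g$ acts. For $k\in\Z$ consider the subcategories
$$\mathcal B_F(k,\pm):=j_*\big(p^*D^b(F)\otimes\OO_D(k)\big)_\pm\ \subset\ \mathcal T:=D^b([\widetilde Y/A],\beta).$$
The blow-up formula decomposes $\mathcal T$ into the categories $\mathcal B_F(k,\pm)\simeq D^b(F)$ with $1-c\leq k\leq-1$, in increasing order of $k$, followed by $D^b([Y/A],\beta)$. Pieces with different $F$ are completely orthogonal, and so are $\mathcal B_F(k,+)$ and $\mathcal B_F(k,-)$.

The root stack formula identifies $D^b(X,\alpha)$ with an orthogonal of the admissible subcategory
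$$\mathcal C:=\bigoplus_F j_*D^b(D)_{\epsilon_F}$$
for certain signs $\epsilon_F$. To see that the pieces have this form, note that $\alpha|_D=0$, as it vanishes on $D\times B\langle g\rangle$. So the piece belonging to $D$ consists of the objects pulled back from $D$ and tensored with a fixed line bundle, on which $g$ acts by a constant sign.

In the first decomposition we may place the pieces $\mathcal B_F(1-c,-\epsilon_F)$ at the left end. Mutating them to the right end tensors them with $\omega_{\widetilde Y}^{-1}$. This line bundle has degree $c-1$ on the fibres of $p$, and the reflection $g$ acts on its restriction to $D$ by $-1$. So these pieces become $\mathcal B_F(0,\epsilon_F)$. The new decomposition contains $\mathcal B_F(k,\epsilon_F)$ for all $1-c\leq k\leq0$, and these categories generate $\mathcal C$ by the projective bundle formula.

Thus $\mathcal T$ has a full exceptional collection with a subcollection that generates $\mathcal C$. Mutate the other members to the right of this subcollection. They then form a full exceptional collection of ${}^\perp\mathcal C$. The two orthogonals of $\mathcal C$ are equivalent, which proves the proposition.
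\end{proof}

\subsection{The Torelli map in genus three}\label{sb:torelli}
Let $\mathcal M$ and $\mathcal A$ be the fine moduli spaces over $\C$ of smooth genus three curves and of principally polarized abelian threefolds, with symplectic level three structure. Let $\jmath$ be the involution of $\mathcal M$ that negates the level structure. Its fixed locus is the hyperelliptic divisor. By Oort--Steenbrink \cite{OS}, the Torelli map identifies $\mathcal M/\jmath$ with an open subset of $\mathcal A$. So it is a double cover of that open subset, branched along the smooth divisor $\mathcal H$ of hyperelliptic Jacobians.

The involution $\jmath$ lifts to the universal curve, and on a fixed fibre the lift is the hyperelliptic involution. The relative Jacobian is the pull-back of the universal abelian scheme over $\mathcal A$. The lift acts on it by $(-1)\times\jmath$, because it negates the level structure.

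\section{An abelian quotient of a product of lines}\label{sec:quotient}
Write $\F_4=\F_2(\omega)$, with conjugation $a\mapsto\bar a$. We identify its additive group with the subgroup of $\PGL_2(\C)$ generated by $t\mapsto-t$ and $t\mapsto1/t$. Two elements $a,b$ have a common fixed point on $\PP^1$ if and only if the alternating form $\langle a,b\rangle:=\operatorname{Tr}(a\bar b)\in\F_2$ vanishes. For an elementary abelian $2$-group $A$, the commutator identifies $H^2(A,\C^*)$ with the alternating forms on $A$. The class of the above projective representation is $\langle\,,\rangle$.

Let $A:=\F_4^2$ act on $Y:=(\PP^1)^4$ through the four linear forms
$$p_1=x,\qquad p_2=y,\qquad p_3=x+y,\qquad p_4=x+\omega y,$$
and put $\beta_i:=p_i^*\langle\,,\rangle$.

\begin{lemma}\label{lem:stab}
All stabilizers of $A$ on $Y$ have order at most two. Each component $F$ of the non-free locus is a point or a projective line, and an element preserving $F$ fixes it pointwise.
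\end{lemma}

\begin{proof}
Suppose that $g=(x,y)\neq0$ and $g'=(x',y')$ have a common fixed point. Then $\beta_i(g,g')=0$ for all $i$. The first two equations give $x\bar x',y\bar y'\in\F_2$. The other two give $\operatorname{Tr}(m)=\operatorname{Tr}(\bar\omega m)=0$ for $m:=x\bar y'+x'\bar y$, so $m=0$. If $x\neq0$, then $x'=\epsilon x$ with $\epsilon\in\F_2$, and $m=0$ yields $y'=\epsilon y$. The case $y\neq0$ is symmetric. Hence $g'\in\langle g\rangle$.

At most one $p_i(g)$ vanishes, so each component $F$ of $Y^g$ is a point or a line. An element preserving $F$ has a fixed point on $F$, and therefore lies in $\langle g\rangle$.
\end{proof}

Let $\widetilde Y$ be the blow-up of the non-free locus and put $W:=\widetilde Y/A$. This is a smooth projective unirational fourfold.

\begin{proposition}\label{prop:W}
There is a smooth conic bundle $P\to W$, defined over $\overline\Q$, whose class $\alpha\in\Br(W)$ is nonzero. Both $W$ and $P$ have full exceptional collections.
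\end{proposition}

\begin{proof}
The alternating forms on $A\simeq\F_2^4$ form a space of dimension six, spanned by the forms of rank two. So there is an $\F_2$-linear surjection $p\colon A\to\F_4$ such that $\beta:=p^*\langle\,,\rangle$ is not in the span of $\beta_1,\dots,\beta_4$. Let $A$ act on a further copy of $\PP^1$ through $p$.

Let $D\subset\widetilde Y$ be an exceptional divisor whose stabilizer $\langle g\rangle$ satisfies $p(g)\neq0$. Choose a fixed point $s_D\in\PP^1$ of $g$. By Lemma \ref{lem:stab} these choices can be made $A$-equivariantly. Perform the elementary transformation of $\widetilde Y\times\PP^1\to\widetilde Y$ along all $D\times\{s_D\}$. We obtain an $A$-equivariant $\PP^1$-bundle $\widetilde P\to\widetilde Y$ whose class on $[\widetilde Y/A]$ is still $\beta$.

Let $r$ be a local equation of $D$ and let $t$ be an affine coordinate of $\PP^1$ centred at $s_D$, both anti-invariant under $g$. Then $t/r$ is a $g$-invariant fibre coordinate of $\widetilde P$. Thus the stabilizers act trivially on the fibres, and $\widetilde P$ descends to a smooth conic bundle $P\to W$. Its class $\alpha$ pulls back to $\beta$.

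The free locus $Y^\circ\subset Y$ has complement of codimension at least three. Hence $\OO(Y^\circ)^*=\C^*$ and $\Pic(Y^\circ)=\Pic(Y)$, and we have an exact sequence
$$\Pic(Y)^A\longrightarrow H^2(A,\C^*)\longrightarrow\Br(Y^\circ/A).$$
The image of the first map is spanned by the $\beta_i$. So $\alpha\neq0$.

The line bundles $\OO(\epsilon_1,\dots,\epsilon_4)$ with $\epsilon_i\in\{0,1\}$ form an $A$-invariant full exceptional collection on $Y$. By \eqref{eq:elagin} and Proposition \ref{prop:KPS}, both $D^b(W)$ and $D^b(W,\alpha)$ have full exceptional collections. These two categories are the components of a semiorthogonal decomposition of $D^b(P)$, by Bernardara \cite{Ber}.
\end{proof}

The conic bundle $P$ comes from a $\PGL_2$-torsor over $W$. Let $\mathcal V$ be its adjoint bundle. It has rank three and trivial determinant, and it carries a nondegenerate quadratic form $q\colon\mathcal V\to\OO_W$ with $P=\{q=0\}\subset\PP(\mathcal V)$.

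\begin{proposition}\label{prop:c3}
The class of $c_3(\mathcal V)$ in $H^6(W,\Z/2)$ is nonzero.
\end{proposition}

\begin{proof}
As $W$ has a full exceptional collection, $[\OO_\Delta]\in K_0(W\times W)$ is a sum of exterior products. Letting this class act on topological $K$-theory shows that $K^1_{\rm top}(W)=0$. In particular $H^3(W,\Z)$ is finite.

Consider $H^3(W,\Z)$ in the Atiyah--Hirzebruch spectral sequence. It receives no nonzero differential, because $H^0(W,\Z)$ survives. All differentials have torsion image, so none hits $H^8(W,\Z)=\Z$. Hence the vanishing of $K^1_{\rm top}(W)$ implies that
$$d_3=Sq^3_\Z\colon H^3(W,\Z)\longrightarrow H^6(W,\Z)$$
is injective. Since $2d_3=0$, the group $H^3(W,\Z)$ is killed by $2$. By Poincar\'e duality the same holds for the torsion subgroup of $H^6(W,\Z)$, which therefore injects into $H^6(W,\Z/2)$. For $b\in H^3(W,\Z)$ with reduction $\bar b$, the reduction of $d_3b$ is $Sq^3\bar b=\bar b^2$. We conclude that $\bar b^2\neq0$ whenever $b\neq0$.

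Let $b$ be the topological class of $\alpha$. It is nonzero, since $\alpha\neq0$ and $H^2(W,\OO_W)=0$. Topologically $\mathcal V$ is the complexification of an $\operatorname{SO}(3)$-bundle with $w_3=\bar b$. So $c_3(\mathcal V)$ reduces to $w_3^2=\bar b^2\neq0$.
\end{proof}

\section{An involution of a quadric bundle}\label{sec:quadric}
We keep the notation of \S\ref{sec:quotient} and consider the bundle of smooth five-dimensional quadrics
$$Q:=\{q(v_1)-q(v_2)+w^2=0\}\subset\PP(\mathcal V\oplus\mathcal V\oplus\OO_W),$$
with projection $\pi\colon Q\to W$. Let $\sigma(v_1:v_2:w):=(v_1:-v_2:w)$. This involution exchanges the two disjoint subvarieties
$$\Pi_\pm:=\{(v:\pm v:0)\}\simeq\PP(\mathcal V),$$
which have codimension three in $Q$. We put $l:=[\Pi_+]$.

\begin{proof}[Proof of Theorem \ref{thm:involution}]
The bundle $Q$ is associated with our $\PGL_2$-torsor through a homomorphism $\PGL_2\to\operatorname{SO}_7$, given by two copies of the adjoint representation and one trivial representation. It is zero on fundamental groups, so it lifts to $\operatorname{Spin}_7$. The spinor bundle of the five-dimensional quadric is therefore $\PGL_2$-equivariant, and induces a vector bundle $\mathcal S$ on $Q$. By Kapranov \cite{Kap}, the sequence $\mathcal S,\OO,\OO(1),\dots,\OO(4)$ restricts to a full exceptional collection on every fibre of $\pi$. By \cite[Theorem 3.1]{Sam} this gives a semiorthogonal decomposition
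$$D^b(Q)=\langle\pi^*D^b(W)\otimes\mathcal S,\ \pi^*D^b(W),\ \dots,\ \pi^*D^b(W)\otimes\OO(4)\rangle.$$
The involution $\sigma$ acts over $W$ and preserves $\OO(1)$. It is induced by an element of $\operatorname{SO}_7$ that centralizes $\PGL_2$, namely $(v_1,v_2,w)\mapsto(-v_1,v_2,-w)$. As $\PGL_2$ is connected, a lift of this element to $\operatorname{Spin}_7$ centralizes $\PGL_2$ as well. Hence $\sigma^*\mathcal S\simeq\mathcal S$. Together with Proposition \ref{prop:W} this proves \eqref{it:coll}.

The fixed locus of $\sigma$ has two components. One is $\{v_1=w=0\}\cap Q\simeq P$. The other is the quadric surface bundle $\{q(v_1)+w^2=0\}$, which is isomorphic to $P\times_WP$. The latter is a smooth conic bundle with a section over $P$, hence the projectivization of a vector bundle. So \eqref{it:fix} also follows from Proposition \ref{prop:W}.

For \eqref{it:move} we restrict $[\Pi_+]-[\Pi_-]$ to $\Pi_+=\PP(\mathcal V)$. The result is $c_3(N)$, where $N$ is the normal bundle of $\Pi_+$ in $Q$. There is an exact sequence
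$$0\longrightarrow N\longrightarrow\mathcal V(1)\oplus\OO(1)\longrightarrow\OO(2)\longrightarrow0.$$
Let $h:=c_1(\OO(1))$. On $\PP(\mathcal V)$ we have $c_3(\mathcal V(1))=h^3+c_2(\mathcal V)h+c_3(\mathcal V)=0$. Modulo $2$ we therefore get
$$c_3(N)=c_3(\mathcal V(1))+h\,c_2(\mathcal V(1))=h^3+c_2(\mathcal V)h=c_3(\mathcal V).$$
This class is nonzero by Proposition \ref{prop:c3}, since $H^6(W)$ injects into $H^6(\PP(\mathcal V))$.
\end{proof}

\section{Degenerations}\label{sec:degeneration}
In this section we prove Theorem \ref{thm:product}. Let $B:=(\mathbb A^1_\C\setminus\{0,1\})^3$, with coordinates $\lambda_1,\lambda_2,\lambda_3$ and function field $K$. Let $\mathcal Z\to B$ be the product of the three Legendre families. There is an isomorphism $\overline K\simeq\C$ over $\overline\Q$ which sends the coordinates to any three algebraically independent numbers. It thus suffices to prove the theorem for the geometric generic fibre, which we denote by $Z=E_1\times E_2\times E_3$ for the rest of this section.

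The group $H^1(E_i)$ has the basis $(x),(x-1)$, and its cup product is alternating and nondegenerate. Let $u_i\in H^1(Z)$ be the pull-back of $(x-1)\in H^1(E_i)$, and put $u:=u_1\cup u_2\cup u_3$. The group scheme $\mathcal Z[2]$ is constant. Identifying its fibres with $H_1(Z,\Z/2)$, we get a surjection
$$e=(u_1,u_2,u_3)\colon\mathcal Z[2]\longrightarrow\F_2^3.$$
Its kernel is Lagrangian for the product polarization.

Finally, let
$$\Xi:=\varinjlim_S H^3(Z\setminus S),$$
where $S$ runs through the closed subsets of codimension at least two. This is a discrete $G_K$-module which contains $H^3(Z)$. It comes with the residue map $\partial$ of \eqref{eq:gysin} and with a restriction map to $H^3(\overline K(Z))$.

\subsection{Degeneration to nodal curves}
Put
$$\kappa:=\C((x_1))((x_2))((x_3)),\qquad L:=\bigcup_{m\geq1}\kappa((s^{1/m})).$$
Then $G_L=G_\kappa$, and $H^3(L)=\Z/2$ is generated by $(x_1)\cup(x_2)\cup(x_3)$. Send $\lambda_1,\lambda_2,\lambda_3$ to elements of $s\C[[s]]$ which are algebraically independent over $\C$, and extend this to an embedding $\overline K\subset\bigcup_m\C((s^{1/m}))\subset L$.

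By Hensel's lemma, $x_i(x_i-1)(x_i-\lambda_i)$ is a square in $L$. So there is a point $z_i\in E_i(L)$ with $x$-coordinate $x_i$. The $x_i$ are algebraically independent over $\overline K$, hence $(z_1,z_2,z_3)$ defines an embedding $\overline K(Z)\subset L$. We obtain linear forms
$$\rho\colon H^3(\overline K(Z))\longrightarrow H^3(L)=\Z/2\qquad\text{and}\qquad\rho\colon\Xi\longrightarrow\Z/2.$$

\begin{lemma}\label{lem:rho}
The form $\rho$ has the following properties.
\begin{enumerate}
\item\label{it:global} For $c\in H^3(Z)$ we have $\rho(c)=\int_Zc\cup u$.
\item\label{it:even} For $\xi\in\Xi$ we have $\rho((-1)^*\xi)=\rho(\xi)$.
\item\label{it:coniveau} Let $V$ be a smooth complex projective variety and $0\neq\theta\in H^{2k}(V)$. If $a\in H^3(\overline K(Z))$ satisfies $\theta\cup a\in N^{k+1}H^{2k+3}(V_{\overline K(Z)})$, then $\rho(a)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
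The pull-back along $z_i$ sends $(x)$ to $(x_i)$, and it kills $(x-1)$ and $H^2(E_i)$. So both sides in \eqref{it:global} equal the coefficient of $(x)\otimes(x)\otimes(x)$ in the K\"unneth expansion of $c$.

For \eqref{it:even} we evaluate the unramified class defined by $\xi$, as in \eqref{eq:pairing}, on the zero-cycle
$$([z_1]-[0])\times([z_2]-[0])\times([z_3]-[0]).$$
Seven of its eight points have a coordinate equal to $0$. They lie over points of $Z$ whose residue fields have transcendence degree at most two over $\overline K$, so they contribute nothing. The value is therefore $\rho(\xi)$. Replacing each $z_i$ by $-z_i$ gives the value $\rho((-1)^*\xi)$. Since $[-z_i]-[0]=-([z_i]-[0])$ in $\CH_0(E_{i,L})$, the two values agree.

For \eqref{it:coniveau}, suppose that $\rho(a)=1$. Then $\theta\cup(x_1)\cup(x_2)\cup(x_3)$ has coniveau at least $k+1$ over $L$, and hence over $\kappa((s^{1/m}))$ for some $m$. The same is then true for its product with $(s^{1/m})$.

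Now let $F=F_0((t))$ with $\C\subset F_0$, and let $b\in H^i(V_{F_0})$. Suppose that $b\cup(t)$ vanishes outside a closed subset $S\subset V_F$ of codimension at least $k+1$. The closure of $S$ in $V_{F_0[[t]]}$ meets the special fibre in a subset $S_0$ of codimension at least $k+1$. The residue map $H^{i+1}(V_F\setminus S)\to H^i(V_{F_0}\setminus S_0)$ sends $b\cup(t)$ to $b$, so $b$ vanishes outside $S_0$. Applying this four times gives $\theta\in N^{k+1}H^{2k}(V)=0$, a contradiction.
\end{proof}

\subsection{Degeneration to hyperelliptic curves}

\begin{lemma}\label{lem:curve}
Let $\Sigma\subsetneq B$ be a closed subset. There is a point of codimension one in $B\setminus\Sigma$, with strict henselization $R$, for which the following data exist:
\begin{enumerate}
\item a ramified quadratic extension $R'/R$ of discrete valuation rings, with involution $\jmath$;
\item a smooth projective curve $\mathcal C/R'$ of genus three with an involution $\iota$ over $\jmath$, such that the special fibre $C_0$ is hyperelliptic and $\iota|_{C_0}$ is its hyperelliptic involution;
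\item an $R'$-morphism $f\colon\mathcal C\to\mathcal Z_{R'}$, equivariant for $\iota$ and $(-1)\times\jmath$, such that $e\circ f$ maps the eight Weierstrass points of $C_0$ bijectively onto $\F_2^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak h^3\to B(\C)$ be the universal cover, viewed as the diagonal locus in the Siegel space $\mathfrak h_3$. The fibre of $\mathcal Z$ at $\tau$ is $\Lambda_\R/\Lambda$ with the complex structure $\tau$, where $\Lambda=\Z^6$ is the standard symplectic lattice. We regard $e$ as a map on $\Lambda/2$.

Take a complex hyperelliptic curve of genus three and label its Weierstrass points by $\F_2^3$. The $2$-torsion of its Jacobian consists of the even subsets of $\F_2^3$ modulo complements, and the Weil pairing is the parity of the intersection. Summing the elements of a subset gives a surjection onto $\F_2^3$. Its kernel consists of zero and the seven classes of affine planes. It is therefore Lagrangian, and it contains no difference of two distinct Weierstrass points. The group $\Sp_6(\Z)$ acts transitively on the Lagrangians of $\Lambda/2$. So we can mark the curve in such a way that this kernel is $\ker(e)$. Let $\tau_1\in\mathfrak h_3$ be the resulting period point. Near $\tau_1$ the hyperelliptic periods form a smooth hypersurface $H$, and along $H$ the following holds:
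\begin{equation}\label{eq:separate}
e(p-p')\neq0\quad\text{for all Weierstrass points }p\neq p'.
\end{equation}

Choose $\tau_0\in\mathfrak h^3$ not lying over $\Sigma$. The group $\Sp_6(\R)$ acts transitively on $\mathfrak h_3$, and the stabilizer of a point acts irreducibly on its tangent space. Hence there is $g_0\in\Sp_6(\R)$ with $g_0^{-1}\tau_0=\tau_1$ such that $g_0^{-1}\mathfrak h^3$ meets $H$ transversally at $\tau_1$. By weak approximation there are elements $g\in\Sp_6(\Z_{(2)})$ with $g\equiv1\bmod2$ arbitrarily close to $g_0$. For $g$ close enough, $g^{-1}\mathfrak h^3$ meets $H$ transversally at a point $g^{-1}\tau$, where $\tau$ does not lie over $\Sigma$.

Let $n$ be an odd integer with $ng\Lambda\subset\Lambda$ and $n\Lambda\subset g\Lambda$. The tori $\Lambda_\R/g\Lambda$ over $\mathfrak h^3$ are principally polarized, and their period map is $g^{-1}$. They are the quotients of the fibres of $\mathcal Z$ by the finite subgroup $n^{-1}g\Lambda/\Lambda$. So they form a principally polarized abelian scheme $\mathcal J$ over a connected finite \'etale cover $B'\to B$. We may assume that $\mathcal J$ has a level three structure. Multiplication by $n$ on $\Lambda_\R$ gives an isogeny $\varphi\colon\mathcal J\to\mathcal Z_{B'}$. In terms of the markings it acts on first homology by $ng$, which is the identity modulo $2$.

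The classifying map $B'\to\mathcal A$ is transversal to $\mathcal H$ at the image of $\tau$. Let $R$ be the strict henselization of $B'$ at the generic point of the component of the preimage of $\mathcal H$ through this point. It is also a strict henselization of $B$ at a codimension one point outside $\Sigma$. By \S\ref{sb:torelli} and transversality, $\Spec R':=\Spec R\times_{\mathcal A}\mathcal M$ gives a ramified quadratic extension of discrete valuation rings. The universal curve pulls back to a curve $\mathcal C$ with an involution $\iota$ as required. Its Jacobian is $\mathcal J_{R'}$, on which $\iota$ induces $(-1)\times\jmath$.

At a Weierstrass point of $C_0$, choose a $\iota$-anti-invariant function on $\mathcal C$ that restricts to a local parameter on $C_0$. As $R'$ is strictly henselian, its zero locus contains a unique section through this point, and this section is equivariant. Let $f$ be the associated Abel--Jacobi map followed by $\varphi$. It is equivariant, so it sends the Weierstrass points of $C_0$ to $2$-torsion points. Condition \eqref{eq:separate} is locally constant in families of hyperelliptic curves, so $e\circ f$ is injective on these eight points.
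\end{proof}

For $\xi\in\Xi$ we define a locally constant function
$$\rho_\xi\colon G_K\longrightarrow\Z/2,\qquad\gamma\longmapsto\rho(\gamma\xi).$$
It depends additively on $\xi$.

\begin{proposition}\label{prop:infinite}
The set of functions $\{\rho_\xi\mid\xi\in\Xi\}$ is infinite.
\end{proposition}

\begin{proof}
Suppose that it is finite. Then there is a finite Galois extension $K'/K$ with
\begin{equation}\label{eq:invariant}
\rho(\gamma\xi)=\rho(\xi)\quad\text{for all }\gamma\in G_{K'}\text{ and }\xi\in\Xi.
\end{equation}
Apply Lemma \ref{lem:curve} to the branch locus $\Sigma$ of $K'/K$, and embed $F:=\operatorname{Frac}(R)$ into $\overline K$ over $K$. Then $K'\subset F$ and $G_F\simeq\widehat\Z$. Let $\gamma$ be a topological generator.

Dividing by the involutions, we obtain smooth proper morphisms from $[\mathcal C/\mu_2]$ and $[\mathcal Z_{R'}/\mu_2]$ to $\mathfrak S:=[\Spec R'/\mu_2]$. The generic point of $\mathfrak S$ is $\Spec F$. Over it, $f$ induces a morphism $f\colon C\to Z'$ of $F$-varieties. Here $Z'=E_1'\times E_2'\times E_3'$ is the form of $Z$ on which $\gamma$ acts through $\gamma':=(-1)\circ\gamma$.

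The curves $E_i$ are pairwise non-isogenous. So the class of any one-cycle on $Z$ is a combination of the classes of the three coordinate axes. Choose integers $m_i$ such that
$$z:=f_*[C]-\sum_im_i[E_i']$$
has trivial class in $H^4(Z)$, where $E_i'\subset Z'$ is the $i$-th axis through the origin. Choose $\xi\in H^3(Z\setminus|z|)$ with $\partial\xi=z$, and put $c:=\gamma'\xi-\xi\in H^3(Z)$. By Lemma \ref{lem:rho}\eqref{it:even} and \eqref{eq:invariant}, we have $\rho(c)=0$. We now compute $\rho(c)$ in a second way.

The class $u_i$ is represented by an isogeny of degree two onto the $i$-th factor of $\mathcal Z$. This double cover is equivariant for $-1$, so $u_i$ extends to a class in $H^1([\mathcal Z_{R'}/\mu_2])$. The extension vanishes where the $i$-th coordinate is zero. In particular $u$ vanishes on each axis $E_i'$. By Lemma \ref{lem:rho}\eqref{it:global} and \eqref{eq:AJ},
$$\rho(c)=\int_{C/F}f^*u\ \in\ H^1(F)=\Z/2.$$
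The right hand side is the restriction of the class $\int_{[\mathcal C/\mu_2]/\mathfrak S}f^*u\in H^1(\mathfrak S)$. The group $H^1(\mathfrak S)$ is generated by the class $w$ of the cover $\Spec R'\to\mathfrak S$. This class is nonzero both on $\Spec F$ and on the closed point $B\mu_2$. So we may compute the integral on the special fibre, in the equivariant cohomology of $C_0$.

The fixed points on $C_0$ are the Weierstrass points $p$, and the Euler class of the tangent line at each of them is $w^2$. Write $e(f(p))=(e_1(p),e_2(p),e_3(p))$. On the double cover defining $u_i$, the involution $-1$ exchanges the two points over $f(p)$ if and only if $e_i(p)=1$. Hence $f^*u_i$ restricts to $e_i(p)w$ at $p$. The localization formula gives
$$\int_{[C_0/\mu_2]/B\mu_2}f^*u=\sum_p\frac{e_1(p)e_2(p)e_3(p)\,w^3}{w^2}=w,$$
because exactly one Weierstrass point is sent to $(1,1,1)$. Thus $\rho(c)=1$, which is a contradiction.
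\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product}]
We write $V\times Z$ for the product over $\overline K$ and $\theta\in H^{2k}(V)$ for the class of $T$. Let $\Xi_0$ be the kernel of
$$\Xi\longrightarrow\CH^{k+2}(V\times Z)/2,\qquad\xi\longmapsto T\times\partial\xi.$$
We have to show that $\Xi_0$ has infinite index. By Proposition \ref{prop:infinite}, it is enough to prove that the elements of $\Xi_0$ give only finitely many functions $\rho_\xi$.

Let $\xi\in H^3(Z\setminus S)$ lie in $\Xi_0$, and represent $T$ by a cycle with support $|T|$. The product of $\xi$ with the class of $T$ in $H^{2k}_{|T|}(V)$ is supported on $|T|\times(Z\setminus S)$. By excision it defines a class
$$\xi_1\in H^{2k+3}\big((V\times Z)\setminus(|T|\times S)\big),$$
which has residue $T\times\partial\xi$ and restricts to $\theta\times\xi$ on $V\times(Z\setminus S)$.

Modulo $2$, the cycle $T\times\partial\xi$ is a sum of divisors of rational functions on subvarieties of codimension $k+1$. Push forward the Kummer classes of these functions. This gives a class $\xi_2$ of degree $2k+3$, defined outside a closed subset of codimension $k+2$ and supported in codimension $k+1$, with the same residue as $\xi_1$. By \eqref{eq:gysin}, the difference $\xi_1-\xi_2$ extends to a class $\eta(\xi)\in H^{2k+3}(V\times Z)$. Over the generic point of $Z$ we obtain
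$$\theta\cup\xi-\eta(\xi)\in N^{k+1}H^{2k+3}(V_{\overline K(Z)}).$$

Suppose that $\xi,\xi'\in\Xi_0$ satisfy $\eta(\xi)=\eta(\xi')$. Then $\theta\cup(\xi-\xi')$ has coniveau at least $k+1$. The group $G_K$ fixes $\theta$ and preserves the coniveau filtration, so the same is true of $\theta\cup\gamma(\xi-\xi')$ for all $\gamma\in G_K$. Lemma \ref{lem:rho}\eqref{it:coniveau} now gives $\rho_\xi=\rho_{\xi'}$. Since $H^{2k+3}(V\times Z)$ is finite, the theorem follows.
\end{proof}

\section{Proof of the main results}
Let $(Q,\sigma,l)$ be as in Theorem \ref{thm:involution}. For a complex elliptic curve $E$, let $\Z/2$ act on $Q\times E$ by $(\sigma,-1)$. We denote by $X_E$ the quotient of the blow-up of $Q\times E$ along the fixed locus.

\begin{proposition}\label{prop:XE}
The variety $X_E$ is smooth and projective of dimension $10$, and it has a full exceptional collection.
\end{proposition}

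\begin{proof}
The stack $[E/\pm1]$ is the square root stack of $\PP^1$ along four points, so it has a full exceptional collection. As $H^2(\Z/2,\C^*)=0$, Theorem \ref{thm:involution}\eqref{it:coll} and \eqref{eq:elagin} show that $[(Q\times E)/(\Z/2)]$ has one too. The fixed locus is $Q^\sigma\times E[2]$. Its components have codimension at least two, and they have full exceptional collections by Theorem \ref{thm:involution}\eqref{it:fix}. So Proposition \ref{prop:KPS} applies with trivial twists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Z=E_1\times E_2\times E_3$ be as in Theorem \ref{thm:product} and put $X:=X_{E_1}\times X_{E_2}\times X_{E_3}$. Exterior products of the collections from Proposition \ref{prop:XE} form a full exceptional collection on $X$.

The integral Chow motive of $E_i$ splits as $\mathbf 1\oplus h^1(E_i)\oplus\mathbf L$, and the inversion of $E_i$ acts on $h^1(E_i)$ by $-1$. Let $\CH^2(Z)^-$ be the direct summand of $\CH^2(Z)$ cut out by $h^1(E_1)\otimes h^1(E_2)\otimes h^1(E_3)$. Each of the other summands is a direct summand of a Chow group of a surface $E_i\times E_j$, so it is finite modulo $2$. Hence $\CH^2(Z)^-/2$ has finite index in $\CH^2(Z)/2$.

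Put $t:=l-\sigma_*l$ and $T:=t\times t\times t\in\CH^9(Q^3)$. By Theorem \ref{thm:involution}\eqref{it:move} and the K\"unneth formula, $T$ has nonzero class in $H^{18}(Q^3,\Z/2)$. By Theorem \ref{thm:product}, the cycles $T\times z$ with $z\in\CH^2(Z)^-$ represent infinitely many classes in $\CH^{11}(Q^3\times Z)/2$.

Let $\widetilde X$ be the product of the three blow-ups. It comes with a birational morphism $b\colon\widetilde X\to Q^3\times Z$ and with a flat quotient map $r\colon\widetilde X\to X$ for the group $(\Z/2)^3$. Let $\sigma_i$ be the involution $(\sigma,-1)$ of the factor $Q\times E_i$. The composition $r^*r_*$ is the sum over the group, $b$ is equivariant, and $b_*b^*$ is the identity. So for $z\in\CH^2(Z)^-$ we have
$$b_*r^*\big(r_*b^*(l\times l\times l\times z)\big)=\prod_{i=1}^3(1+\sigma_{i*})(l\times l\times l\times z)=T\times z.$$
Thus $b_*r^*$ maps $\CH^{11}(X)/2$ onto an infinite group, and $\CH^{11}(X)/2$ is infinite.

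Algebraically trivial cycles form a divisible group, and cycles modulo homological equivalence form a finitely generated one. Therefore $\Griff^{11}(X)/2$ is infinite as well. On the other hand $K_0(X)$ is finitely generated, and the kernel of the map from $\CH^{11}(X)$ to the corresponding graded piece of $K_0(X)$ is killed by $10!$, see \cite[Example 15.3.6]{Ful}. So the subquotient $\Griff^{11}(X)$ has a subgroup $G$ of finite exponent with finitely generated quotient. Then $G/2$ is infinite. As $G$ has finite exponent, its $2$-torsion subgroup is infinite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Embed $X$ into $\PP^m_\C$, which is possible for $m\geq61$, and let $X'$ be the blow-up along $X$. It is rational, and it has a full exceptional collection by Orlov's blow-up formula \cite{Orl}. The blow-up formula for cycles shows that $\Griff^{11}(X)$ is a direct summand of $\Griff^{11+i}(X')$ for $1\leq i\leq m-31$.
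\end{proof}

\end{document}
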